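# Stanley's symmetric chain conjecture for long rectangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L(m,n)$ be the lattice of partitions inside an $m\times n$ rectangle. Stanley conjectured in 1980 that it has a symmetric chain decomposition. This is known when $\min(m,n)\le 6$. We prove it for every $m$ and all sufficiently large $n$. For fixed $m\ge5$ we show that there are $\exp(\Theta(n^m))$ decompositions. For rectangles of arbitrary shape we prove the conjecture asymptotically: as $m+n\to\infty$, disjoint symmetric chains cover a proportion $1-o(1)$ of $L(m,n)$.

## 1. Introduction

Write
$$P=L(m,n)=\{x\in\mathbb Z^m:0\le x_1\le\dots\le x_m\le n\},$$
ordered coordinatewise and ranked by $|x|=\sum x_i$. Put $N=mn$. Let $P_k$ be the set of elements of rank $k$, and put
$$p_k=|P_k|,\qquad D_k=p_k-p_{k-1},\qquad w_k=D_k/p_k .$$
The $p_k$ are the coefficients of the Gaussian polynomial $\binom{m+n}{m}_q$. Sylvester proved that $D_k\ge0$ for $k\le (N+1)/2$. Melczer, Panova and Pemantle [MPP] found sharp asymptotics for $p_k$ and $D_k$ when $m\asymp n$. As they point out, the known proofs of unimodality do not give the desired structural explanation, a symmetric chain decomposition.

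A *symmetric chain* is a saturated chain from some rank $k$ to rank $N-k$. A *symmetric chain decomposition* (SCD) is a partition of $P$ into symmetric chains. Stanley [S] proved that $L(m,n)$ is strongly Sperner and conjectured that it always has an SCD.

**Previous results.** The cases $m\le2$ are elementary. The cases $m=3,4$ are due to Riess [R], Lindström [L] and West [We]. Wen settled $m=5$ [W5] and, in 2026, $m=6$ [W6], by computer-verified constructions. O'Hara [O] found an SCD of a poset with the same elements but more relations. Dhand [Dh] found one for a subposet of "generic" elements. Dorward [Do] conjectured that for fixed $m>1$ the number of SCDs grows superexponentially in $n$, and proved this for $m=2$. To our knowledge, there was no $m\ge7$ for which even one SCD was known to exist for all large $n$.

**Theorem 1.** *For every $m$ there is $n_0(m)$ such that $L(m,n)$ has an SCD for all $n\ge n_0(m)$. For each fixed $m\ge5$, the number of SCDs is $\exp(\Theta(n^m))$ as $n\to\infty$.*

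In particular, Dorward's conjecture holds for all $m\ge5$.

**Theorem 2.** *There is an absolute constant $C$ such that, for all $n\ge m\ge1$, some family of disjoint symmetric chains covers all but a proportion at most $Cm^{-1/7}$ of $L(m,n)$.*

Since $L(m,n)\cong L(n,m)$, the two theorems together show that the uncovered proportion can be made to tend to zero whenever $m+n\to\infty$. We do not prove the conjecture for every rectangle. The threshold $n_0(m)$ comes from compactness arguments and is not computed.

**Method.** Griggs [G] constructed SCDs from the middle rank outwards in rank-symmetric, unimodal posets with the *normalized matching property*. That property says that $|B|-|A|\ge w_k|B|$ whenever $B\subseteq P_k$ contains all upper covers of $A\subseteq P_{k-1}$. It fails in $L(m,n)$, because $(j,\dots,j)$ has only one upper cover. We show that the failure is very small.

**Theorem 3.** *Let $m\ge5$. There are $c,C>0$, depending only on $m$, such that for all $n$, all $1\le k\le (N+1)/2$, and all $A,B$ as above,*
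$$|B|-|A|\ \ge\ w_k|B|+\frac{c\,\min(|B|,\,p_k-|B|)-C}{k}.$$

Integrality absorbs the error $C/k$, so Griggs's construction runs until only boundedly many ranks remain at each end. To finish, we reserve in advance a family of chains whose ends can be reconnected by any even permutation. The positive term in Theorem 3 lets us force all the longest chains into this family. Reserving a switching network is an idea familiar from absorption arguments, for example [KLOP].

**Standard tools.** Besides the theorems of Sylvester, Hall and Menger, integrality of network flows, and Azuma's inequality, we use the following.

* A product of chains has log-concave rank numbers and the normalized matching property [H]. Hence it has a random maximal chain that is uniform on each rank [K].
* If $X\subset\mathbb Z^d$ is finite, then $|X|^{d-1}$ is at most the product of the sizes of its $d$ projections along coordinate axes [LW].
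* A subset $X$ of the grid $[r]^d$ has at least $\min(|X|,r^d-|X|)/r$ boundary edges [BL].

## 2. Notation and an extension lemma

In Sections 2–5, $m$ is fixed, $d=m-1$, and constants may depend on $m$. The symbol $C$ denotes a constant that may change from line to line.

The *gaps* of $x$ are $x_1,\ x_2-x_1,\dots,\ x_m-x_{m-1},\ n-x_m$. We put $x_{m+1}=n$. Let $G_k$ be the bipartite cover graph with *lower* vertices $P_{k-1}$ and *upper* vertices $P_k$.

In a bipartite graph with lower and upper vertices, an *up-set* is a set $S=A\cup B$, with lower part $A$ and upper part $B$, such that $B$ contains all neighbours of $A$. Its *surplus* is $\sigma(S)=|B|-|A|$.

If $k\le n$, then $G_k$ does not depend on $n$, and the injection $x\mapsto x+e_m$ shows that all its up-sets have $\sigma\ge0$.

The map $x^*=(n-x_m,\dots,n-x_1)$ reverses the order. For an up-set $S$ of $G_k$, let $S^*$ be the image under this map of the *complement* of $S$. It is an up-set of $G_{N-k+1}$. Its lower part has size $p_k-|B|$, and
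$$\sigma(S^*)=\sigma(S)-D_k. \tag{1}$$

Suppose ranks $k,\dots,N-k$ have been partitioned into symmetric chains. Let $Y$ be the set of chains that reach rank $k$. To extend the partition by one rank at each end, we must match both $P_{k-1}$ and $P_{N-k+1}$ onto the same subset of $Y$. The two relevant bipartite graphs are copies of $G_k$, with their upper vertices identified with $Y$.

**Lemma 4.** *Consider two bipartite graphs with lower vertex sets $X,X'$ and common upper vertex set $Y\ne\emptyset$, where $|X|=|X'|=|Y|-D$ and $D\ge0$. Call $T\subseteq Y$ terminal if both $X$ and $X'$ can be matched onto $Y\setminus T$.*

*(a) If $\sigma(S)>D|B|/|Y|-\frac12$ for all up-sets of both graphs, then a terminal set exists.*

*(b) Let $u:Y\to[0,1]$ have total mass $D$, and suppose $\sigma(S)\ge u(B)$ for all up-sets of both graphs. Then for every $Z\subseteq Y$ there is a terminal set $T$ with $|T\cap Z|\ge u(Z)$.*

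*Proof.* (a) We need $|X|$ disjoint paths $X\to Y\to X'$. Otherwise there is a vertex cut of size at most $|X|-1$. Let $A\subseteq X$ and $A'\subseteq X'$ be the vertices outside the cut, with neighbourhoods $B,B'$. The cut contains $B\cap B'$, so
$$(|B|-|A|)+(|B'|-|A'|)+|Y\setminus(B\cup B')|\le D-1.$$
By hypothesis the left side exceeds $\frac D{|Y|}\bigl(|B|+|B'|+|Y\setminus(B\cup B')|\bigr)-1\ge D-1$, a contradiction.

(b) By the weighted Hall theorem, each graph has a fractional matching with load $1$ at every lower vertex and load $1-u(y)$ at $y\in Y$. Together they give a flow of value $|X|$ with unit vertex capacities. This flow is a convex combination of integral flows. We obtain a random terminal set containing each $y$ with probability $u(y)$. ∎

## 3. Proof of Theorem 3

A *sequence of type $t$* is a sequence of up-sets $S=A\cup B$ in graphs $G_k$ of $L(m,n)$, with $n\to\infty$ and $k/n\to t$.

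### 3.1. Large sets

Let $f_r$ be the density of a sum of $r$ independent uniform variables on $[0,1]$. Put $\omega_r=f_r'/f_r$ on $(0,r)$. For $r\ge3$ and $I=(t-1,t)\cap(0,r-1)$,
$$f_r(t)=\int_I f_{r-1},\qquad f_r'(t)=\int_I\omega_{r-1}f_{r-1}. \tag{2}$$
So $\omega_r(t)$ is a weighted average of $\omega_{r-1}$ over $I$. The function $\omega_2$ equals $1/t$ on $(0,1)$ and $-1/(2-t)$ on $(1,2)$. By induction, $\omega_r$ is continuous and strictly decreasing for $r\ge3$, and
$$\omega_r(t)<\omega_{r-1}(t-1)\qquad(r\ge4,\ 1<t<r). \tag{3}$$
Also $\omega_r(r-t)=-\omega_r(t)$, and $\omega_r(t)=(r-1)/t$ for $t<1$.

Let $q_r(k)$ count the points of $\{0,\dots,n\}^r$ with sum $k$. Riemann sums give $q_r(k)=n^{r-1}f_r(k/n)+O(n^{r-2})$ for $r\ge2$. Hence, for $m\ge3$,
$$q_m(k)-q_m(k-1)=q_{m-1}(k)-q_{m-1}(k-n-1)=n^{m-2}f_m'(k/n)+O(n^{m-3}).$$

**Lemma 5.** *Let $m\ge3$ and $0<t<m$. For every sequence of type $t$:*

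*(a) $p_k\sim n^{m-1}f_m(t)/m!$ and $nw_k\to\omega_m(t)$;*

*(b) $\liminf\,(\sigma(S)-w_k|B|)/n^{m-2}\ge0$;*

*(c) the inequality in (b) is strict if $|B|/p_k$ tends to a limit in $(0,1)$.*

*Proof.* **Passing to the cube.** Let $\tilde S=\tilde A\cup\tilde B$ be the preimage of $S$ under the sorting map $\{0,\dots,n\}^m\to P$. It is an up-set invariant under permutations of coordinates. Let $H_i$ be the hyperplane $x_i=x_{i+1}$, for $1\le i<m$. A point on no $H_i$ has $m!$ preimages, and a point on exactly one has $m!/2$. Only $O(n^{m-3})$ points of each rank lie on two or more. Thus
$$\sigma(S)=\frac{\sigma(\tilde S)}{m!}+\frac12\sum_i\bigl(|B\cap H_i|-|A\cap H_i|\bigr)+O(n^{m-3}).$$
Choose $j\notin\{i,i+1\}$. Translation by $e_j$ maps $A\cap H_i$ into $B\cap H_i$, apart from the $O(n^{m-3})$ points with $x_j=x_{j+1}$. Therefore
$$\sigma(S)\ge\sigma(\tilde S)/m!-O(n^{m-3}). \tag{4}$$
Applying (4) to all of $G_k$ and to all of $G_{N-k+1}$ gives $D_k=(q_m(k)-q_m(k-1))/m!+O(n^{m-3})$. Also $p_k=q_m(k)/m!+O(n^{m-2})$. This proves (a).

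Put $\tilde w=1-q_m(k-1)/q_m(k)$ and $E=\sigma(\tilde S)-\tilde w|\tilde B|$. We have $n\tilde w\to\omega_m(t)$ and $|\tilde B|/m!=|B|+O(n^{m-2})$. By (4), it suffices to prove (b) and (c) with $E$ in place of $\sigma(S)-w_k|B|$.

**A coupling.** We follow the proof of Harper's product theorem, keeping track of the slack. Write $q=q_{m-1}$. Let $X$ and $X'$ be the last coordinates of uniform points of the cube of ranks $k-1$ and $k$.

By log-concavity of $q$, the variable $X$ is stochastically at most $X'$. The laws of $X'$ and $X+1$ are both proportional to $q(k-j)$, on $[0,n]$ and $[1,n+1]$ respectively. So $X'$ is stochastically at most $X+1$. The quantile coupling therefore has $X\le X'\le X+1$. Put
$$\pi_j=\Pr(X=j,\ X'=j+1)=\Pr(X\le j)-\Pr(X'\le j).$$

Let $a_j$ and $b_j$ be the densities of $\tilde A$ and $\tilde B$ in the slices $x_m=j$ of their respective ranks. For nonempty slices, normalized matching gives $b_j\ge a_j$, and translation by $e_m$ gives $b_{j+1}\ge a_j$. Hence
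$$E=q_m(k-1)\,\mathbb E(b_{X'}-a_X)\ \ge\ \sum_j q_m(k-1)\,\pi_j\,(b_{j+1}-a_j)\ \ge\ 0. \tag{5}$$
This proves (b).

**Strictness.** By telescoping, uniformly in $\xi=j/n$,
$$\begin{aligned}q_m(k-1)\pi_j&=q(k-1-j)-q(k)+\tilde w\sum_{i=0}^j q(k-i)\\&=n^{m-2}\Bigl(\int_{t-\xi}^t\bigl(\omega_m(t)f_{m-1}-f_{m-1}'\bigr)+o(1)\Bigr).\end{aligned}$$
By (2) and the strict decrease of $\omega_{m-1}$, the integral is positive when $t-\xi\in(t-1,t)\cap(0,m-1)$. This holds whenever $\xi$ is a coordinate of a point of
$$\Omega=\{y\in(0,1)^m:\textstyle\sum y_i=t\}.$$

The number of boundary edges of $\tilde S$ of the form $\{x,x+e_m\}$ with $x_m=j$ is $(b_{j+1}-a_j)q(k-1-j)$, and $q=O(n^{m-2})$. Suppose that $E=o(n^{m-2})$ along a subsequence. By (5) and symmetry, $\tilde S$ then has $o(n^{m-2})$ boundary edges over each compact subset of $\Omega$, dilated by $n$.

Project rank $k$ to its first $d$ coordinates. Adjacent grid points lift to $x+e_i$ and $x+e_m$ for some $x$. If exactly one of these lies in $\tilde B$, there is a boundary edge at $x$. By the grid isoperimetric inequality, in the dilate of any fixed closed cube inside the projection of $\Omega$, the density of $\tilde B$ is within $o(1)$ of $0$ or $1$. Overlapping cubes must agree, and $\Omega$ is connected. So $|\tilde B|/q_m(k)$ is within $o(1)$ of $0$ or $1$. This proves (c). ∎

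Whenever $n>2k$ we may replace $n$ by $2k$ without changing $G_k$. So part (a) and compactness give
$$0\le kw_k\le C\quad\bigl(1\le k\le\tfrac{N+1}2\bigr);\qquad kw_k\to d,\quad p_k\asymp k^{d}\quad(k\to\infty,\ n\ge k). \tag{6}$$

### 3.2. Small sets

**Lemma 6.** *Let $m\ge3$. Every up-set $S$ of a graph $G_k$ of $L(m,\infty)$ satisfies $|S|^{1-1/d}\le C(\sigma(S)+1)$.*

*Proof.* Write $\sigma=\sigma(S)$. Delete the last coordinate to obtain $A'\subseteq B'\subseteq L(d,\infty)$, with $|B'\setminus A'|=\sigma$. Let $U$ be the set of elements of $L(d,\infty)\setminus A'$ that cover an element of $A'$. Each element of $U$ lies in $B'\setminus A'$, or has the form $x'+e_d$ with $x\in A$ and $x_d=x_m$.

If such an $x$ is not constant, then $x+e_i\in B$ for some $i<d$. The projection of $x+e_i$ is not in $A'$, because $x+e_i-e_m$ is not weakly increasing. So there are at most $d\sigma+1$ such $x$, and $|U|\le m\sigma+1$.

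The vectors $v_i=e_i+\dots+e_d$ form a basis of $\mathbb Z^d$. Every line parallel to $v_i$ that meets $A'$ contains a point $z\in A'$ with $z+v_i\notin A'$. The saturated chain $z,\,z+v_d,\dots,z+v_i$ then meets $U$. So there are at most $d|U|$ such lines. Loomis–Whitney gives $|A|^{d-1}\le(d|U|)^d$. Finally, $|S|=2|A|+\sigma$. ∎

Consequently, for any constant $\Lambda$ and up-sets of $L(m,\infty)$ of size $o(n^d)$,
$$\sigma(S)\ge\Lambda|S|/n-o(1). \tag{7}$$
Indeed, use $\sigma\ge0$ if $|S|\le\sqrt n$, and Lemma 6 otherwise.

**Lemma 7.** *Let $m\ge3$ and $1\le k\le(m-2)n$. Let $S$ be an up-set of $G_k$ with $\sigma(S)=0$ and $|B|\le n/(2m^2)$. Then every element of $B$ is the unique upper cover of an element $(j,\dots,j,n,\dots,n)$, where the block of $n$'s may be empty. In particular $|B|\le m$.*

*Proof.* Let $A_0\cup B_0$ be a connected component of $S$ with $A_0\neq\emptyset$, and take $x\in A_0$. Since $(m-1)x_2\le(m-2)n$, we have $n-x_2\ge n/(m-1)$. So $x_{a+1}-x_a>n/m^2$ for some $2\le a\le m$. This gap changes by at most $2|B|$ within the component, so it is positive throughout $A_0$. Hence $A_0+e_a\subseteq B_0$.

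Thus every component has nonnegative surplus, and so every component has surplus zero. In particular every component has $A_0\ne\emptyset$, and $B_0=A_0+e_a$. It follows that $A_0$ is closed under the moves $x\mapsto x+e_i-e_a$, where $i\ne a$ and $x_i<x_{i+1}$.

Put $g=x_a-x_{a-1}$, which is nonnegative on $A_0$. The move $i=a-1$ is available whenever $g>0$, and it lowers $g$ by $2$. So $g$ is even throughout $A_0$. Any other move lowers $g$ by $1$, so no other move is ever available.

Hence $x_{a+1}=\dots=x_m=n$. Since $|x|<(m-2)n$, this forces $a\ge3$. If $g>0$, the move $i=a-1$ would make the move $i=a-2$ available. So $g=0$ and $x_1=\dots=x_a$. For each $a$, at most one such element has rank $k-1$. ∎

### 3.3. Induction on the number of parts

Define $\rho_m:(-\infty,m)\to(-\infty,\infty]$ as follows. Let $\rho_2(t)$ equal $\infty$ for $t<0$, equal $0$ for $0\le t<1$, and equal $-2/(2-t)$ for $1\le t<2$. For $m\ge3$, let $\rho_m(t)=\infty$ for $t\le0$, and let
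$$\rho_m(t)=\min\{\omega_m(t),\rho_{m-1}(t-1)\}\qquad(0<t<m).$$
Since $\omega_3(t)=-2/(3-t)$ on $[2,3)$, we have $\rho_3=\omega_3$ on $(0,3)$, except that $\rho_3=0$ on $[1,\frac32]$. Since $\omega_4\le0$ on $[2,\frac52]$, (3) gives $\rho_m=\omega_m$ on $(0,m)$ for all $m\ge4$. Using (3) again,
$$\rho_{m-1}(t-1)>\omega_m(t)\qquad(m\ge5,\ 0<t<m). \tag{8}$$

**Proposition 8.** *The following statements hold.*

*$(W_m)$, for $m\ge2$: if $t<m$ and $\rho<\rho_m(t)$, then $n\sigma(S)-\rho|B|$ is bounded below along every sequence of type $t$.*

*$(V_m)$, for $m\ge3$: if $0<t<m$ and $\rho<\rho_{m-1}(t-1)$, then $\sigma(S)\ge\rho|B|/n-o(1)$ along every sequence of type $t$ with $|B|=o(n^{m-1})$.*

By a diagonal argument, $(W_m)$ gives a single lower bound valid for all $n$, all $k$ with $k/n$ in some neighbourhood of $t$, and all up-sets of $G_k$.

*Proof.* **$(W_2)$.** For $t<0$ the sets are eventually empty. For $0\le t<1$, use $\sigma\ge0$. Let $t\ge1$. The graph $G_k$ is a path, parametrized by $x_2-x_1$. Each component of a proper up-set has an upper vertex as one of its ends, so proper up-sets have $\sigma\ge0$. The whole path has $\sigma\ge-1$ and $|B|\sim(2-t)n/2$. The claim follows.

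**$(W_{m-1})\Rightarrow(V_m)$.** We may assume $B\ne\emptyset$, since $|A|\le m|B|$. Choose $\rho'$ with $\rho<\rho'<\rho_{m-1}(t-1)$, and put $\gamma=\rho'-\rho$. In this step, subscripts on $S,A,B$ indicate restrictions on the last coordinate.

The slice $S_j$ is an up-set of the graph $G_{k-j}$ of $L(m-1,j)$. Apply $(W_{m-1})$ with a constant slightly larger than $\rho'$. We obtain $C_0$ such that, for every sufficiently small $\varepsilon>0$ and all large $n$,
$$\sigma(S_j)\ge(\rho'|B_j|-C_0)/n\qquad\text{for }(1-\varepsilon)n\le j\le n .$$
Fix such an $\varepsilon$. Choose $\Lambda\ge|\rho'|$ with $\gamma e^{\varepsilon\Lambda}>\Lambda m+\gamma$.

The set $S_{<j}\cup(A_{j-1}+e_m)\subseteq S$ is an up-set of $L(m,\infty)$ with surplus $\sigma(S_{<j})+|A_{j-1}|$. By (7), uniformly for $j$ in the above range,
$$\sigma(S)\ge\frac{2\Lambda}n|S_{<j}|-|A_{j-1}|+\frac{\rho'}n|B_{\ge j}|-C_0\varepsilon-o(1). \tag{9}$$

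Put $F_j=\Lambda|A_{<j}|+\gamma|B|$. Some $j$ in the range satisfies $n|A_{j-1}|\le F_j$. Otherwise $F_j-F_{j-1}>\Lambda F_j/n$ throughout the range, and so $F_n\ge(1+\Lambda/n)^{\varepsilon n}\gamma|B|$. For large $n$ this contradicts $F_n\le(\Lambda m+\gamma)|B|$.

For this $j$, (9) gives $\sigma(S)\ge\rho|B|/n-C_0\varepsilon-o(1)$. Now let $\varepsilon\to0$.

**$(V_m)\Rightarrow(W_m)$.** First let $t>0$, and suppose that $n\sigma(S)-\rho|B|\to-\infty$. Since $\rho<\omega_m(t)$, Lemma 5 forces $|B|=o(n^{m-1})$. Applying $(V_m)$ with a constant slightly larger than $\rho$ gives $|B|=o(n)$, and then $\sigma(S)=o(1)$. So eventually $\sigma(S)=0$, whence $\rho>0$ and $|B|\to\infty$. But $\rho_m(t)>0$ implies $t<m-2$, so Lemma 7 gives $|B|\le m$. This is a contradiction.

Now let $t\le0$, so that eventually $\sigma\ge0$. If $k$ is bounded above, then so is $|B|$. If $k\to\infty$, view $G_k$ inside $L(m,2k)$. The case $t=\frac12$ gives $2k\sigma(S)\ge|B|-C$. Since eventually $n\ge2k|\rho|$, we get $n\sigma(S)\ge|\rho|(|B|-C)$. ∎

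### 3.4. Completing the proof

For an up-set of $G_k$, write
$$\operatorname{ex}(S)=\sigma(S)-w_k|B|,\qquad \mu(S)=\min(|B|,\,p_k-|B|).$$
Suppose Theorem 3 fails. Then there are up-sets and numbers $c_i\downarrow0$ with $k\operatorname{ex}(S)-c_i\mu(S)\to-\infty$. We may assume $n\le2k$. Then $k,n\to\infty$. Pass to a subsequence of type $t\in[\frac12,\frac m2]$ along which $|B|/p_k$ converges. By Lemma 5(c), the limit is $0$ or $1$. Write $\omega=\omega_m(t)$.

If the limit is $0$, then $\sigma(S)\le(\omega+o(1))|B|/n$. By $(V_m)$ and (8), also $\sigma(S)\ge\rho|B|/n-o(1)$ for some $\rho>\omega$. Thus $|B|=o(n)$ and eventually $\sigma(S)=0$. Lemma 7 gives $|B|\le m$, so $k\operatorname{ex}(S)-c_i\mu(S)$ is bounded. This is a contradiction.

If the limit is $1$, put $h=p_k-|B|$. By (1), $\operatorname{ex}(S)=\sigma(S^*)+w_kh$. Hence $\sigma(S^*)\le(-\omega+o(1))h/n$. The sequence $S^*$ has type $m-t$, and its upper part has size $h+\sigma(S^*)=o(n^{m-1})$. By $(V_m)$ and (8), for some $\rho>\omega_m(m-t)=-\omega$,
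$$\sigma(S^*)\ge\rho\,(h+\sigma(S^*))/n-o(1).$$
Thus $h=o(n)$ and eventually $\sigma(S^*)=0$. Now $(kw_k-c_i)h\to-\infty$. Since $w_k\ge0$, this forces $h\to\infty$ and $kw_k\to0$. So $t=m/2$, and eventually $N-k+1\le(m-2)n$. Lemma 7, applied to $S^*$, gives $h\le m$. This contradiction proves Theorem 3. ∎

## 4. Prescribing a sparse set of edges

Let $m\ge5$ and fix $\kappa>0$. Throughout this section, $k\le(N+1)/2$ is large. By Theorem 3 and (6),
$$\operatorname{ex}(S)\ge-\tfrac14,\qquad w_k\mu(S)\le C\mu(S)/k\le C'(\operatorname{ex}(S)+1). \tag{10}$$
Call a vertex *deep* if all its gaps are at least $\kappa k$. Let $\operatorname{Per}(S)$ be the number of edges with two deep ends, exactly one of which lies in $S$.

**Lemma 9.** *Every up-set $S$ of $G_k$ satisfies $\operatorname{Per}(S)\le C(\operatorname{ex}(S)+1)$.*

*Proof.* By Theorem 3, (1) and (6), every up-set $U$ of $G_k$ or of $G_{N-k+1}$ satisfies
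$$\sigma(U)\ge-C(|U|+1)/k. \tag{11}$$
Fix such a $U$. For a function $\phi$, let $\sigma_\phi$ be its sum over the upper part of $U$ minus its sum over the lower part. Define
$$\chi(x)=\min\Bigl(1,\frac{\text{smallest gap of }x}{\kappa k}\Bigr),\qquad\theta(x)=\min\Bigl(1,\frac{n-x_m}{\kappa k}\Bigr).$$
Then $0\le\chi\le\theta\le1$, and both functions change by $O(1/k)$ along an edge. We bound the three terms of $\sigma(U)=\sigma_\chi+\sigma_{\theta-\chi}+\sigma_{1-\theta}$.

Translation by $e_i$ stays in $P$ wherever $\chi>0$. So $\sigma_\chi\ge\operatorname{Per}_i(U)-C|U|/k$, where $\operatorname{Per}_i$ counts only edges in direction $e_i$.

Translation by $e_m$ stays in $P$ wherever $\theta>0$. So $\sigma_{\theta-\chi}\ge-C|U|/k$.

Finally, $\sigma_{1-\theta}$ is a nonnegative combination, of total weight at most $1$, of the surpluses of the up-sets $U\cap\{x_m\ge j\}$. By (11), it is at least $-C(|U|+1)/k$.

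Summing over $i$ gives $\operatorname{Per}(U)\le m\sigma(U)+C(|U|+1)/k$. Note that $\operatorname{Per}(S^*)=\operatorname{Per}(S)$. Take $U=S$ if $|B|\le p_k/2$, and $U=S^*$ otherwise. In either case $|U|\le2\mu(S)+|\sigma(U)|$ and $|\sigma(U)-\operatorname{ex}(S)|=w_k\mu(S)$. Now apply (10). ∎

Call a matching $F$ in $G_k$ *$R$-sparse* if

* all gaps of all its vertices are at least $2\kappa k$, and
* every set of $\ell^\infty$-diameter at most $R$ meets at most three of its edges.

**Proposition 10.** *There is $R$ such that the following holds for all large $k\le(N+1)/2$. Let $G'$ be obtained from $G_k$ by deleting the vertices of an $R$-sparse matching $F$. Then every up-set $S'=A'\cup B'$ of $G'$ satisfies*
$$\Phi(S'):=\sigma(S')-\frac{D_k}{p_k-|F|}\,|B'|>-\frac12 .$$

*Proof.* Let $s\ge16$ be an integer constant to be chosen, and put $R=2ms$. In this proof, distance means $\ell^\infty$-distance in the first $d$ coordinates. It changes by at most $1$ along an edge. Balls and spheres of an edge $e\in F$ are centred at its lower end, and include vertices of both ranks.

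For large $k$, every lattice point of rank $k-1$ or $k$ within distance $s$ of such a centre is a deep vertex of $G_k$. Each sphere of radius $1\le r\le s$ is connected: contracting its edges in direction $e_m$ gives the boundary of a cube in $\mathbb Z^d$.

By sparsity, each of these $s$-balls meets at most three edges of $F$, and each vertex lies in at most three of the balls. In particular $|F|\le p_k/2$, so $D_k/(p_k-|F|)=O(1/k)$.

Choose $S'$ to minimize $\Phi$.

*Claim. If a component of $S'$, or of its complement in $G'$, meets the $3$-ball of $e\in F$, then it reaches distance $s$ from the centre.*

Suppose not, and let $A_0\cup B_0$ be the component. Its size is bounded in terms of $s$. For nonempty finite $X\subset\mathbb Z^m$, the elementary sumset bound gives
$$|X+\{e_1,\dots,e_m\}|\ge|X|+m-1\ge|X|+4,$$
and the same holds with $-e_i$ in place of $e_i$. At most three vertices of each rank in the $s$-ball have been deleted.

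If the component belongs to $S'$, it follows that $|B_0|\ge|A_0|+1$. Removing it from $S'$ changes $\Phi$ by at most $-1+O_s(1/k)<0$. If it belongs to the complement, then $|A_0|\ge|B_0|+1$, and adding it to $S'$ lowers $\Phi$. Both operations produce up-sets. This contradicts minimality and proves the claim.

Call $e$ *full* if all vertices of $G'$ in its $3$-ball lie in $S'$, *empty* if none do, and *mixed* otherwise. Form $S=A\cup B$ by adding to $S'$ both ends of every full edge and the upper end of every mixed edge.

Then $S$ is an up-set of $G_k$. Indeed, an edge of $F$ adjacent to $A'$ is not empty. The neighbours in $G'$ of a full edge lie in $S'$. An edge of $F$ adjacent to a full edge is not empty, because their $3$-balls share a vertex of $G'$. By construction,
$$\sigma(S)=\sigma(S')+\#\{\text{mixed edges}\}.$$

Let $e$ be mixed. At least $s-8\ge s/2$ of its spheres of radii $3,\dots,s$ contain no deleted vertex. By the claim, each of these meets both $S$ and its complement, and so contains a boundary edge. Hence
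$$\#\{\text{mixed edges}\}\le6\operatorname{Per}(S)/s .$$

Put $h=p_k-|B|$. Let $h'$ be the number of upper vertices of $G'$ outside $S'$, so that $h-h'$ is the number of empty edges. By the claim, the $s$-ball of an empty edge contains at least $s/3$ of these $h'$ vertices. So $h-h'\le9h/s$. Since $|B|+h'\ge p_k/2$,
$$\frac{|B'|}{p_k-|F|}=\frac{|B'|}{|B'|+h'}\le\frac{|B|}{|B|+h'}\le\frac{|B|}{p_k}+\frac{18\,\mu(S)}{s\,p_k}.$$

Combining these estimates with Lemma 9 and (10),
$$\Phi(S')\ge\operatorname{ex}(S)-\frac{6\operatorname{Per}(S)+18w_k\mu(S)}s\ge\operatorname{ex}(S)-\frac Cs(\operatorname{ex}(S)+1),$$
where $C$ does not depend on $s$. Take $s\ge4C$. Then $\Phi(S')\ge\frac34\operatorname{ex}(S)-\frac14>-\frac12$. ∎

## 5. Proof of Theorem 1

By [R, L, We] we may assume $m\ge5$. Fix $\kappa\le1/(8m^2)$, sufficiently small in terms of $m$. Take $R$ from Proposition 10.

### 5.1. A switching network

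**Lemma 11.** *There is $\alpha>0$ such that, for all large $K'$ and all $n$ large in terms of $K'$, there are $T\ge\alpha p_{K'}$ disjoint saturated chains from rank $K'$ to rank $N-K'$, called wires, with the following properties.*

*(i) For $K'<k\le(N+1)/2$, the wire edges in $G_k$ form an $R$-sparse matching. So do the duals of the wire edges in $G_{N-k+1}$.*

*(ii) For every even permutation $\pi$ of the wires, their union can be repartitioned into saturated chains joining the bottom of each wire $i$ to the top of wire $\pi(i)$. Only edges between ranks $N/4$ and $N/2$ are changed.*

*Proof.* **A guide chain.** Let $\zeta:[0,N]\to\mathbb R^m$ be the piecewise linear path with
$$\zeta(0)=0,\qquad\zeta(N/2)=\tfrac n{m+1}(1,2,\dots,m),\qquad\zeta(N)=(n,\dots,n).$$
The point $\zeta(k)$ has coordinate sum $k$, and all its gaps are at least $\min(k,N-k)/m^2$. Every coordinate has slope at least $1/m^2$.

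Refine the chain of points $\lfloor\zeta(\tau)\rfloor$ to a saturated chain $g_0,\dots,g_N$ in $\mathbb Z^m$. Then $\|g_k-\zeta(k)\|_\infty\le m$. So $g$ uses every direction $e_i$ in any $3m^3$ consecutive steps.

We describe a wire by its *offset* from $g_k$, an integer vector with sum zero. The *homes* are the zero-sum vectors in $(4R\mathbb Z)^m$ of $\ell^\infty$-norm at most $\kappa K'$. By (6) there are at least $\alpha p_{K'}$ homes, with $\alpha$ independent of $K'$. Take one wire for each home. A wire keeps its home offset except during the operations below.

**Moving a wire.** We can change an offset by $e_i-e_j$: wait until $g$ steps in direction $e_j$, and let the wire step in direction $e_i$ instead. So, one wire at a time, we can move offsets along any paths in the zero-sum lattice that avoid the other offsets.

**A gate.** Fix a zero-sum vector $a$ at distance at least $4R$ from all homes. Given an ordered triple of wires, move them one at a time to the offsets $a$, $a+e_2-e_1$ and $a+e_3-e_1$. This is possible because the lattice has dimension at least $4$, and the obstacles are widely separated points or pairs of points.

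The three wires now occupy $z+e_1,\ z+e_2,\ z+e_3$ for some $z$. Let them step to
$$z+e_1+e_2,\qquad z+e_2+e_3,\qquad z+e_3+e_1,$$
respectively. Then move them back to their own homes, one at a time.

These six vertices span a hexagon of the cover graph. Switching to its other perfect matching reconnects the three wires by a $3$-cycle and leaves their union unchanged.

Install consecutive gates for all ordered triples, and repeat this list $T$ times. Every even permutation is a product of at most $T$ three-cycles, so it is obtained by switching suitable gates. The number of ranks used and all offsets are bounded in terms of $K'$. For large $n$ we can therefore place all gates strictly between ranks $N/4$ and $N/2$. This gives (ii).

The gap condition in (i) follows from the bound on the gaps of $\zeta$. It holds at homes because $\kappa\le1/(8m^2)$ and $K'$ is large, and during gates because $n$ is large. In particular the wires lie in $P$.

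A set of diameter at most $R$ that meets the edge of a wire at home can meet only one other wire edge, that of the moving wire. Any other set meets only edges of the current triple. This gives (i). ∎

### 5.2. Making all long chains wires

**Lemma 12.** *Let $\alpha>0$. Let $K$ be large, let $K'$ be large in terms of $K$, and let $n\ge2K'$. Suppose ranks $K',\dots,N-K'$ are partitioned into symmetric chains, and at least $\alpha p_{K'}$ of the chains reaching rank $K'$ are marked. Then the chains can be extended to a partition of ranks $K,\dots,N-K$ into symmetric chains in which every chain reaching rank $K$ is marked.*

*Proof.* We extend successively for $k=K',\dots,K+1$. Let $Y$ be the set of chains reaching rank $k$, let $Z\subseteq Y$ be the unmarked ones, and put $z_k=|Z|/p_k$.

Let $E\subseteq Y$ consist of the chains whose bottom element, or the dual of whose top element, has the form $(j,\dots,j,j+1)$. Then $|E|\le2$, and $E=\emptyset$ unless $k\equiv1\pmod m$.

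Let $z'$ be the proportion of unmarked chains in $Y\setminus E$, and put $w'=D_k/(p_k-|E|)$. By (6), we can fix $\delta\in(0,1)$ with $2\delta kw_k\le c/2$ for all $k$, where $c$ comes from Theorem 3. Define
$$u=\begin{cases}0&\text{on }E,\\ w'(1+\delta(1-z'))&\text{on }Z\setminus E,\\ w'(1-\delta z')&\text{elsewhere.}\end{cases}$$
Then $u(Y)=D_k$ and $0\le u\le C/k$. For large $k$, we have $|u-w_k|\le2\delta w_k$ outside $E$.

We check the hypothesis of Lemma 4(b). Summing $u-w_k$ over $B$, or over its complement, gives
$$u(B)\le w_k|B|+2\delta w_k\mu(S)+2w_k .$$
By Theorem 3, $\sigma(S)\ge u(B)$ whenever $\mu(S)$ exceeds some constant $C_1$. Two cases remain.

* Suppose $|B|\le C_1$. Then $u(B)<1$ and $\sigma(S)\ge0$. If $\sigma(S)=0$, then Lemma 7 and $k\le n$ give $B\subseteq E$, so $u(B)=0$.
* Suppose $p_k-|B|\le C_1$. Theorem 3 gives $\sigma(S)>D_k-1$, so $\sigma(S)\ge D_k\ge u(B)$.

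We can therefore extend the partition so that at least $u(Z)$ unmarked chains end at rank $k$. We have $u(Z)=D_k\bigl(z'+\delta z'(1-z')\bigr)$ and $z'=z_k+O(1/p_k)$. With (6), this gives
$$z_{k-1}\le z_k-\frac\delta k\,z_k(1-z_k)+Ck^{-m}.$$
For large $K$, it follows first that $z_k\le1-\alpha/2$ throughout, and then that
$$z_{2K}\le\prod_{2K<k\le K'}\Bigl(1-\frac{\delta\alpha}{2k}\Bigr)+CK^{-d}.$$
The product tends to $0$ as $K'\to\infty$. So, for large $K'$, at most $C_2$ unmarked chains reach rank $2K$, where $C_2$ is independent of $K$.

At least $K/2$ of the remaining steps have $E=\emptyset$. At each of these, $u(Z)>0$ unless $Z$ is empty, so at least one unmarked chain ends. Taking $K>2C_2$ completes the proof. ∎

### 5.3. Existence

Take $\alpha$ from Lemma 11. Choose $K$ as in Lemma 12, with $D_K\ge2$. Then choose $K'$ large, and then $n$ large. Construct the wires.

**Step 1: ranks $K',\dots,N-K'$.** We partition the elements outside the wires into symmetric chains, from the middle outwards.

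If $N$ is even, start with singletons in the middle rank. If $N$ is odd, apply Proposition 10 with $k=(N+1)/2$, where $D_k=0$. Hall's theorem then gives a perfect matching between the two middle ranks, with the wires removed.

Now extend for $k=\lfloor N/2\rfloor,\dots,K'+1$. By Lemma 11(i) and Proposition 10, both graphs with the wires removed satisfy the hypothesis of Lemma 4(a). So every step is possible, whatever choices were made earlier. Adding the wires gives a partition of ranks $K',\dots,N-K'$ into symmetric chains.

**Step 2: ranks $K,\dots,N-K$.** Mark the wires and apply Lemma 12. Each of the $p_K$ chains from rank $K$ to rank $N-K$ is now an extension of a wire. Call these chains *long*.

**Step 3: the two ends.** The injections $x\mapsto x+e_m$ partition ranks $0,\dots,K$ into $p_K$ saturated chains, one ending at each element of $P_K$. Call them *lower tails*. Their duals are the *upper tails*. Each long chain meets one tail of each kind, and the two kinds have the same multiset of lengths.

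Choose a permutation $\pi$ of the long chains such that the lower tail of $i$ and the upper tail of $\pi(i)$ have equal length. Since $D_K\ge2$, at least two lower tails are singletons. So we may take $\pi$ to be even.

Extend $\pi$ by the identity on the other wires, reconnect using Lemma 11(ii), and attach the tails. The reconnected long chains become symmetric. All other chains keep their endpoints. This is an SCD of $L(m,n)$.

### 5.4. Counting

An SCD is determined by the successor, if any, of each element. So there are at most $(m+1)^{|P|}=\exp(O(n^m))$ SCDs.

For the lower bound, consider an extension in Step 1 with $N/8\le k<N/4$. Call $z\in P_{k-2}$ *usable* if

* all gaps of $z$ are at least $3\kappa k$, and
* the three elements $z+e_i+e_j$, for $1\le i<j\le3$, lie on non-wire chains whose current top elements have all gaps at least $3\kappa k$.

Only $O(\kappa n^d+n^{d-1})$ elements of any rank have a gap smaller than $3\kappa k$. The number of wires is bounded, and $p_{k-2}\asymp n^d$. Since $\kappa$ is small, there are $\Omega(n^d)$ usable points.

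For a usable $z$, extend its three chains downwards along a perfect matching of the hexagon above $z$, and upwards in direction $e_1$. Greedily select $\Omega(n^d)$ usable points so that these edges, for different points, are at distance more than $R$ from one another and from the wires. This is possible because each point conflicts with boundedly many others, and boundedly many conflict with the wires.

Together with the wire edges, these edges form $R$-sparse matchings on both sides, and they extend the same set of chains. Proposition 10 and Lemma 4(a) complete the extension. Each selected hexagon can then be switched independently, giving $\exp(\Omega(n^d))$ different extensions.

There are $\Omega(n)$ such steps, and every sequence of choices can be completed. Step 3 does not alter edges in these ranks. We obtain $\exp(\Omega(n^m))$ distinct SCDs. ∎

## 6. Proof of Theorem 2

In this section all constants are absolute. We may assume that $m$ is large. Put
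$$M=m+n,\qquad V=\frac{mn(M+1)}{12},\qquad\delta=m^{-1/7},\qquad\eta=m^{-4/9}.$$
The rank of a uniform element of $P$ has mean $N/2$ and variance $V$ [MW]. Call a rank $k\le N/2$ *central* if
$$N/2-k\le\sqrt{V/\delta}\qquad\text{and}\qquad p_k\ge\frac{|P|}{m(N+1)} .$$
The central ranks form an interval ending at $\lfloor N/2\rfloor$. By Chebyshev's inequality, these ranks and their duals contain all but a proportion $O(\delta)$ of $P$.

An element of given rank is determined by its first $m-1$ coordinates, so $p_k\le m|P|/M$. Hence the sizes of two central ranks differ by a factor of at most $m^3$.

Given nonnegative weights on chains, the *load* of an element is the total weight of the chains through it.

**Lemma 13.** *There is $\varepsilon=O(\eta/\delta)$ with the following property. For central ranks $a<b$, the saturated chains from $P_a$ to $P_b$ can be weighted so that the total weight is at least $(1-\varepsilon)p_a$, all loads are at most $1$, and all loads on $P_b$ are at most $p_a/p_b$.*

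*Proof.* **Case 1: $n>m^5$.** An element of given rank with two equal coordinates is determined by its other $m-2$ coordinates. So, for central $j$,
$$0\le p_j-\frac{q_m(j)}{m!}\le\binom{M-2}{m-2}\le\frac{m^2|P|}{n^2}\le\frac{2p_j}m .$$
Take a random maximal chain of $\{0,\dots,n\}^m$ that is uniform on each rank. Sort its elements, restrict it to ranks $a,\dots,b$, and give its law total weight $(1-2/m)p_a$. The loads on $P_j$ are at most $m!\,(1-2/m)p_a/q_m(j)\le p_a/p_j$, as required.

**Case 2: $n\le m^5$.** Identify $x$ with the subset $\{x_i+i\}$ of $[M]$. A cover moves one element from some $j$ to $j+1$. Give that edge Proctor's weight $j(M-j)$ [P]. Let $Z^+(x)$ and $Z^-(x)$ be the total weights of the edges going up and down from $x$. Summation by parts gives
$$Z^+(x)-Z^-(x)=\sum_{i=1}^m\bigl(M+1-2(x_i+i)\bigr)=N-2|x|. \tag{12}$$
The mean of $Z^+$ on $P$ is
$$\bar Z=\frac{mn}{M(M-1)}\sum_j j(M-j)=2V\ge\frac{mM^2}{12}.$$
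Also $Z^+\le mM^2/4\le3\bar Z$.

Call $x$ *bad* if $|Z^+(x)-\bar Z|>\eta\bar Z$. Replacing one element of the subset changes $Z^+$ by at most $M^2$. By Azuma's inequality, there are at most $2e^{-\eta^2m/288}|P|$ bad elements. Since $n\le m^5$, this is at most $\eta p_j$ for every central $j$. Therefore
$$W_j:=\sum_{x\in P_j}Z^+(x)=(1+O(\eta))\bar Zp_j\qquad(j\text{ central}).$$
By (12), $W_{j-1}=W_j-(N-2j)p_j$.

For a chain $x^a,\dots,x^b$, let $\Pi$ be the product of its edge weights. Define two weightings by
$$\nu^\pm=\frac{\Pi}{\bar Z\prod_{a<j<b}Z^\pm(x^j)} .$$
The weighting $\nu^+$ describes the upward weighted random walk, started with mass $Z^+/\bar Z$ on $P_a$. Its total weight is $W_a/\bar Z$. Since $Z^-\le Z^+$ in these ranks, induction on the rank shows that its loads are at most $Z^+/\bar Z$. The weighting $\nu^-$ describes the downward walk, and its loads on $P_b$ equal $Z^-/\bar Z$.

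Discard from $\nu^+$ all chains through bad elements. The remaining weight is $(1-O(\eta))p_a$, and all loads are at most $1+\eta$.

For central $j$, the numbers $(N-2j)/\bar Z$ are at most $\eta$, and their sum is $O(1/\delta)$. So on each remaining chain,
$$\begin{aligned}\frac{\nu^+}{\nu^-}=\prod_{a<j<b}\Bigl(1-\frac{N-2j}{Z^+(x^j)}\Bigr)&=\bigl(1+O(\eta/\delta)\bigr)\prod_{a<j<b}\frac{W_{j-1}}{W_j}\\&=\bigl(1+O(\eta/\delta)\bigr)\frac{p_a}{p_b}.\end{aligned}$$
Hence the remaining loads on $P_b$ are at most $(1+O(\eta/\delta))p_a/p_b$. Rescaling by $1-O(\eta/\delta)$ proves the lemma. ∎

Put $b_0=\lfloor N/2\rfloor$. For $i\ge1$, let $b_i$ be the least central rank with $p_{b_i}\ge(1-\delta)^ip_{b_0}$. The least central rank is reached after $J=O(\delta^{-1}\log m)$ steps.

We construct families $\mathcal C_i$ of at least $(1-2i\varepsilon)p_{b_i}$ disjoint saturated chains from rank $b_i$ to rank $N-b_i$. Each member of $\mathcal C_i$ will extend a member of $\mathcal C_{i-1}$.

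For $\mathcal C_0$, take the middle singletons if $N$ is even. If $N$ is odd, take a perfect matching between the two middle ranks, which exists by [S].

Given $\mathcal C_{i-1}$, put $a=b_i$ and $b=b_{i-1}$. If $a=b$, keep the same family. Otherwise use the weighting of Lemma 13 below the chains, and its dual above them. Send through each chain of $\mathcal C_{i-1}$ the smaller of the loads at its two ends.

On each side, the total shortfall of the loads from $p_a/p_b$ is at most $\varepsilon p_a$. So we obtain a flow from $P_a$ to $P_{N-a}$, with unit vertex capacities, of value at least
$$\frac{p_a}{p_b}|\mathcal C_{i-1}|-2\varepsilon p_a\ge(1-2i\varepsilon)p_a .$$
Integrality of flows gives $\mathcal C_i$. Chains that are not extended are kept as they are.

All the resulting chains are disjoint and symmetric. If $b_i\le k<b_{i-1}$, then $p_{b_i}\ge(1-\delta)p_k$. So the chains cover a proportion at least $(1-2J\varepsilon)(1-\delta)$ of every central rank and of its dual. Finally,
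$$J\varepsilon=O(m^{-10/63}\log m)=O(\delta).$$
The uncovered proportion of $P$ is therefore $O(m^{-1/7})$. ∎

## References

[BL] B. Bollobás and I. Leader, *Edge-isoperimetric inequalities in the grid*, Combinatorica 11 (1991).

[Dh] V. Dhand, *Tropical decomposition of Young's partition lattice*, J. Algebraic Combin. 39 (2014).

[Do] R. Dorward, *On the number of symmetric chain decompositions of the minuscule lattices $L(m,n)$ and $M(n)$*, arXiv:2606.15891.

[G] J. R. Griggs, *Sufficient conditions for a symmetric chain order*, SIAM J. Appl. Math. 32 (1977).

[H] L. H. Harper, *The morphology of partially ordered sets*, J. Combin. Theory Ser. A 17 (1974).

[K] D. J. Kleitman, *On an extremal property of antichains in partial orders. The LYM property and some of its implications and applications*, in Combinatorics, Math. Centre Tracts, 1974.

[KLOP] D. Kühn, J. Lapinskas, D. Osthus and V. Patel, *Proof of a conjecture of Thomassen on Hamilton cycles in highly connected tournaments*, Proc. London Math. Soc. 109 (2014).

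[L] B. Lindström, *A partition of $L(3,n)$ into saturated symmetric chains*, European J. Combin. 1 (1980).

[LW] L. H. Loomis and H. Whitney, *An inequality related to the isoperimetric inequality*, Bull. Amer. Math. Soc. 55 (1949).

[MPP] S. Melczer, G. Panova and R. Pemantle, *Counting partitions inside a rectangle*, SIAM J. Discrete Math. 34 (2020).

[MW] H. B. Mann and D. R. Whitney, *On a test of whether one of two random variables is stochastically larger than the other*, Ann. Math. Statist. 18 (1947).

[O] K. M. O'Hara, *Unimodality of Gaussian coefficients: a constructive proof*, J. Combin. Theory Ser. A 53 (1990).

[P] R. A. Proctor, *Solution of two difficult combinatorial problems with linear algebra*, Amer. Math. Monthly 89 (1982).

[R] W. Riess, *Zwei Optimierungsprobleme auf Ordnungen*, Erlangen, 1978.

[S] R. P. Stanley, *Weyl groups, the hard Lefschetz theorem, and the Sperner property*, SIAM J. Algebraic Discrete Methods 1 (1980).

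[W5] X. Wen, *A symmetric chain decomposition of $L(5,n)$*, Enumer. Combin. Appl. 4 (2024), S2R5.

[W6] X. Wen, *A symmetric chain decomposition of $L(6,n)$*, arXiv:2604.23042.

[We] D. B. West, *A symmetric chain decomposition of $L(4,n)$*, European J. Combin. 1 (1980).
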